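\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{IntroThm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\H}{{\mathbb H}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\id}{\operatorname{id}}
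\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Sm}{{\mathbf{Sm}}}
\newcommand{\Corr}{{\mathbf{Corr}}^{\rm fr}}
\newcommand{\Nis}{{\rm Nis}}
\newcommand{\et}{{\text{\rm \'et}}}
\newcommand{\eff}{{\rm eff}}
\newcommand{\un}[1]{\langle #1\rangle}

\begin{document}

\title{Strict homotopy invariance over a base}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Voevodsky's theorem on the homotopy invariance of Nisnevich cohomology over an arbitrary base $S$, for presheaves with transfers or framed transfers which are killed by an integer invertible on $S$. Over a connected noetherian base of positive dimension, these are the only coefficients for which the theorem holds.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Voevodsky \cite{Voevodsky} showed that a homotopy invariant presheaf with transfers over a perfect field is {\em strictly} homotopy invariant: the Nisnevich cohomology of the associated sheaf is again homotopy invariant. This result is the reason that effective motives over a field can be computed with the Suslin complex. It has been extended to framed transfers by Garkusha--Panin \cite{GP} (see also \cite{DP, EHKSY}), and to imperfect fields by Suslin \cite{Suslin} and Druzhinin \cite{DrFields}. The purpose of this paper is to determine for which coefficients it remains true over a base-scheme $S$.

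One cannot hope for all coefficients. Strict homotopy invariance implies that $\A^1$-localization preserves connectivity, and Morel's conjecture \cite{Morel} to this effect was disproved by Ayoub \cite{Ayoub} over bases of dimension at least two. The known positive results modify the statement. Schmidt--Strunk \cite{SS}, Deshmukh--Hogadi--Kulkarni--Yadav \cite{DHKY} and Druzhinin \cite{DrConn} prove connectivity theorems with a loss of $\dim S$ degrees. Druzhinin--Kolderup--{\O}stv{\ae}r \cite{DKO} prove strict homotopy invariance over one-dimensional bases, under the additional hypothesis that the cohomology for an auxiliary topology is already homotopy invariant.

We show that no modification is needed for torsion prime to the residue characteristics, whatever the dimension or the singularities of $S$.

\begin{IntroThm}\label{thm:A}
Let $S$ be a quasi-compact and quasi-separated scheme, let $n$ be an integer invertible on $S$, and let $F$ be a homotopy invariant presheaf with framed transfers on $\Sm/S$ such that $nF=0$. Then
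\[
H^i_\Nis(X,F_\Nis)\to H^i_\Nis(X\times\A^1,F_\Nis)
\]
is an isomorphism for all $X\in\Sm/S$ and all $i\ge0$.
\end{IntroThm}

This covers presheaves with transfers in the sense of Voevodsky and Cisinski--D\'eglise \cite{CD}, and for these the result is the best possible.

\begin{IntroThm}\label{thm:B}
Let $S$ be a connected noetherian scheme with $0<\dim S<\infty$, and let $\Lambda$ be a commutative ring. The following are equivalent.
\begin{enumerate}
\item $\Lambda$ is killed by an integer which is invertible on $S$.
\item Every homotopy invariant presheaf of $\Lambda$-modules with transfers on $\Sm/S$ is strictly homotopy invariant.
\item The Nisnevich sheaf associated to every such presheaf is homotopy invariant.
\end{enumerate}
\end{IntroThm}

It follows that the category $DM^\eff(S,\Z/n)$ has the same description as over a perfect field. Morphisms are computed by the Suslin complex, the connectivity theorem holds with no loss, and the homotopy invariant sheaves with transfers form the heart of a $t$-structure (theorem~\ref{thm:DM}). Since the base is arbitrary, theorem~\ref{thm:A} also says something about singular schemes. For instance, the Nisnevich cohomology of the Bloch--Ogus sheaves $\sH^q(\mu_n^{\otimes j})$ and of the sheaves $\sK_q/n$ is homotopy invariant on all quasi-compact and quasi-separated $\Z[1/n]$-schemes (corollary~\ref{cor:Singular}).

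The proof rests on a computation along the closed fiber of the affine line over a henselian local ring (theorem~\ref{thm:Fiber}). This has two ingredients. The first is a pair of moving lemmas for correspondences on curves. They give a case of the excision theorems of \cite{Voevodsky, GP, DP}, in a form valid over any field and requiring very little transfer structure. The second is a rigidity statement, proved by the method of Suslin, Gabber and Suslin--Voevodsky \cite{GabberK, SV}, which was adapted to framed transfers over a field in \cite{AD, DrPairs}. Lifting framed correspondences along henselian pairs, as we do, is a technique of \cite{Hoyois, DKO}. An induction on the cohomological degree and on the dimension of the local ring then gives theorem~\ref{thm:A}. We make no use of the theorem over a field, nor of purity or a presentation lemma.

In \S\ref{sec:Transfers} we recall framed transfers and isolate the rules by which we will compute with them. In \S\ref{sec:SHI} we state theorem~\ref{thm:Fiber} and deduce theorem~\ref{thm:A} from it. The moving lemmas are in \S\ref{sec:Moving}, and the proof of theorem~\ref{thm:Fiber} is completed in \S\ref{sec:Fiber}. The applications, and the proof of theorem~\ref{thm:B}, are in \S\ref{sec:Motives}.

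\section{Transfers and traces}\label{sec:Transfers}

\subsection{Framed presheaves}
We write $\Sm/S$ for the category of smooth separated $S$-schemes of finite presentation. A presheaf $F$ is {\em homotopy invariant} if $F(X)\to F(X\times\A^1)$ is an isomorphism for all $X$. Unless otherwise indicated, sheaves and cohomology refer to the Nisnevich topology, and $H^i(X,F)$ means $H^i_\Nis(X,F_\Nis)$. The zero-section gives a decomposition
\[
H^i(X\times\A^1,F)=H^i(X,F)\oplus NH^i(X,F).
\]

We use the $\infty$-category $\Corr_S$ of \cite{EHKSY}. Its objects are those of $\Sm/S$. A morphism from $X$ to $Y$ is a diagram of $S$-schemes $X\leftarrow Z\to Y$, with $Z\to X$ finite and syntomic, together with a trivialization of the cotangent complex $L_{Z/X}$ in the $K$-theory space of $Z$. A {\em framed presheaf} is an additive presheaf of abelian groups on the homotopy category of $\Corr_S$.

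For $S$ noetherian, passing to the cycle of $Z$ defines a functor to the category of finite correspondences \cite[\S5.3]{EHKSY}. Thus a presheaf with transfers in the sense of \cite{CD} is a framed presheaf.

The product over $S$ makes $\Corr_S$ symmetric monoidal. An endomorphism $a$ of the unit object $S$ therefore acts naturally on every presheaf on $\Corr_S$, through the maps $\id_X\otimes a$.

An $S$-scheme $S'$ is {\em essentially smooth} if it is the limit of a cofiltered system in $\Sm/S$ with affine \'etale transition maps. We evaluate presheaves on such schemes by taking the colimit. Framed correspondences over $S'$ descend to a finite stage, so a framed presheaf on $\Sm/S$ restricts to one on $\Sm/S'$. Restriction preserves homotopy invariance and commutes with Nisnevich cohomology.

\begin{lem}\label{lem:CohTransfers}
Let $F$ be a framed presheaf on $\Sm/S$, and let $U\subset S$ be a quasi-compact open subscheme. Then $X\mapsto H^q(X\times_SU,F)$ is a framed presheaf on $\Sm/S$. It is killed by every endomorphism $a$ of $S$ in $\Corr_S$ which kills $F$.
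\end{lem}

\begin{proof}
Using the functor $\Corr_S\to\Corr_U$, we may assume that $U=S$. Let $L$ be Nisnevich localization on additive presheaves of spaces on $\Corr_S$. It commutes with forgetting the transfers \cite[\S3.2]{EHKSY}. If $E=K(F,q)$ is the Eilenberg--MacLane presheaf, then $\pi_0LE=H^q(-,F)$, whence the first assertion. By naturality and the universal property of $E\to LE$, the action of $a$ on $LE$ is obtained by applying $L$ to its action on $E$. The latter is the constant map.
\end{proof}

\subsection{Systems of equations}
All the correspondences that we need are given by explicit equations.

\begin{definition}
Let $T$ be an affine scheme. A {\em system over $T$} is a triple $(P,Z,f)$, where $P$ is an affine scheme \'etale over $\A^m_T$, $f=(f_1,\ldots,f_m)$ is a sequence of functions on $P$, and $Z$ is an open and closed subscheme of $V(f)$ which is finite over $T$. We call $Z$ the {\em support}.
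\end{definition}

Let $I_Z$ be the ideal of $Z$ in $P$. By Nakayama's lemma, to say that a finitely presented closed subscheme $Z$ is open and closed in $V(f)$ is to say that the $f_i$ lie in $I_Z$ and generate $I_Z/I_Z^2$.

\begin{definition}\label{def:Traces}
A {\em presheaf with traces} is a presheaf of abelian groups $G$ on the affine schemes in $\Sm/S$, taking finite disjoint unions to products, together with a homomorphism
\[
[f]_Z:G(P)\to G(T)
\]
for each system $(P,Z,f)$ over each $T$, subject to the following rules.
\begin{enumerate}
\item[(T1)] The maps $[f]_Z$ commute with base change in $T$.
\item[(T2)] $[f]_{Z\amalg Z'}=[f]_Z+[f]_{Z'}$.
\item[(T3)] Let $e:P'\to P$ be \'etale, with $P'$ affine, and let $Z'$ be an open and closed subscheme of $e^{-1}(Z)$ mapping isomorphically to $Z$. Then $[f]_Z=[e^*f]_{Z'}\circ e^*$.
\item[(T4)] Let $\gamma:P\to P\times\A^1$ be the graph of a function $h$, and let $z$ be the coordinate on $\A^1$. Then $[f,z-h]_{\gamma(Z)}=[f]_Z\circ\gamma^*$.
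\item[(T5)] Suppose that $m=1$, let $y$ be the coordinate on $\A^1_T$, and let $s$ be a section of $P\to T$. Then $[y-s^*y]_{s(T)}=s^*$.
\end{enumerate}
We omit the subscript $Z$ if $Z=V(f)$.
\end{definition}

A framed presheaf is a presheaf with traces. Indeed, the support of a system is syntomic over $T$, with cotangent complex $I_Z/I_Z^2\to\Omega_{P/T}|_Z$. The $f_i$ and the differentials of the coordinates are bases of the two terms. This makes $T\leftarrow Z\to P$ a framed correspondence, and (T1)--(T5) are identities between such correspondences. Traces extend to essentially smooth affine schemes by passing to the limit.

\begin{lem}\label{lem:Homotopy}
Let $G$ be a homotopy invariant presheaf with traces.
\begin{enumerate}
\item Given a system over $T\times\A^1$ with ambient scheme $P\times\A^1$, its fibers at $0$ and $1$ define the same map $G(P)\to G(T)$.
\item Let $(P,Z,f)$ and $(P,Z,f')$ be systems over $T$. If $f'\equiv Ef$ modulo $I_Z^2$, where $E$ is a product of elementary matrices over $\sO(Z)$, then $[f']_Z=[f]_Z$.
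\end{enumerate}
\end{lem}

\begin{proof}
The first assertion follows from (T1). For the second, lift the elementary factors of $E$ to $P$. Multiplying their off-diagonal entries by a parameter $\lambda$ gives a system with support $Z\times\A^1$ joining $f$ to $Ef$. The system $(1-\lambda)Ef+\lambda f'$, with the same support, joins $Ef$ to $f'$.
\end{proof}

We recall that a $2\times2$ matrix of determinant one which is triangular or anti-diagonal is a product of elementary matrices.

\subsection{The operators $n_\epsilon$}
Let $F$ be a homotopy invariant framed presheaf. For a unit $u$ on $T$ and an integer $n\ge1$, the equations $uz$ and $z^n$ on $\A^1_T$, followed by the projection to $T$, define framed correspondences from $T$ to $T$. We denote these by $\un{u}$ and $n_\epsilon$. We have $\un1=\id$ and $\un{uv}=\un u\un v$.

By lemma~\ref{lem:Homotopy}, we may replace $z^n$ by any monic polynomial of degree $n$ without changing the action on $F$. Taking $z^{n-1}(z-1)$ gives $n_\epsilon=1+\un{-1}(n-1)_\epsilon$, and hence the usual formula
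\begin{equation}\label{eqn:Neps}
n_\epsilon=\sum_{i=0}^{n-1}\un{-1}^i.
\end{equation}

\begin{lem}\label{lem:Power}
Let $P$ be affine and \'etale over $\A^1_T$, let $u$ be a unit on $P$, and let $g$ be a function on $P$ with $V(g)$ finite over $T$. Then $[ug^n]=n_\epsilon\circ[ug]$ as maps $F(P)\to F(T)$.
\end{lem}

\begin{proof}
Let $\pr:P\times\A^1\to P$ be the projection. Then
\[
[ug^n]=[ug^n,z-g]\pr^*=[uz^n,z-g]\pr^*=[uz^n,-g]\pr^*=[ug,z^n]\pr^*.
\]
The first equality is (T4), and the second and fourth follow from lemma~\ref{lem:Homotopy}(2). For the third, we use the equations $(uz^n,\lambda z-g)$. Their zero scheme has the same reduction as $V(g)\times\A^1$, so it is finite over $T\times\A^1$. Finally, $[ug,z^n]\pr^*$ is induced by the tensor product of the correspondences defining $[ug]$ and $n_\epsilon$.
\end{proof}

\begin{lem}\label{lem:Torsion}
Let $R$ be a henselian local ring, and let $F$ be a homotopy invariant framed presheaf on $\Sm/R$ which is killed by an integer $n\ge1$ invertible in $R$. Then $F$ is killed by $m_\epsilon$ for some integer $m\ge1$ invertible in $R$.
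\end{lem}

\begin{proof}
If $2$ is invertible in $R$, take $m=2n$ and use \eqref{eqn:Neps}.

Otherwise $n$ is odd, and $F=F^+\oplus F^-$, where $\un{-1}=\pm1$ on $F^\pm$. We show that $F^-=0$, so that $m=n$ will do. Note that $d_\epsilon=1$ on $F^-$ for $d$ odd.

By Hensel's lemma, the seventh cyclotomic polynomial has a monic cubic factor $q$ over $R$. Let $R'=R[z]/(q)$. The pull-back $F^-(X)\to F^-(X_{R'})$, followed by the transfer defined by $q$, is $3_\epsilon=1$. So we may work over $R'$, which is an algebra over $\Z[1/7,\zeta]$ with $\zeta$ a primitive seventh root of unity.

For a unit $u$, the automorphism $z\mapsto uz$ of $V(z^3)$ multiplies $z^3$ by $u^3$ and $dz$ by $u$. Hence $\un{u^2}3_\epsilon=3_\epsilon$, and so $\un{u^2}=1$ on $F^-$. Now $-7$ and $\zeta$ are squares in $\Z[\zeta]$. Computing $7_\epsilon$ on $F^-$ with the polynomial $z^7-1$ gives
\[
1=7_\epsilon=\sum_{i=0}^6\un{7\zeta^{-i}}=7\un{-1}=-7.
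\]
Thus $F^-$ is killed by $8$ and by $n$, and is zero.
\end{proof}

\section{Strict homotopy invariance}\label{sec:SHI}

\subsection{Cohomology along the closed fiber}
Let $R$ be a noetherian henselian local ring with residue field $k$, and let $i:\A^1_k\to\A^1_R$ be the inclusion. For a sheaf $\sF$ on $\Sm/R$, we write $i^*\sF$ for the sheaf on the small Nisnevich site of $\A^1_k$ obtained by restricting $\sF$ to the small site of $\A^1_R$ and pulling back. The following result will be proved in \S\ref{sec:Fiber}.

\begin{thm}\label{thm:Fiber}
Let $F$ be a homotopy invariant framed presheaf on $\Sm/R$, with $n_\epsilon F=0$ for some $n$ invertible in $R$. Then the natural map
\[
F(R)\to R\Gamma(\A^1_k,i^*F_\Nis)
\]
is a quasi-isomorphism.
\end{thm}

\subsection{The induction}

\begin{lem}\label{lem:Local}
Let $S$ be noetherian, $F$ a presheaf on $\Sm/S$, and $X\in\Sm/S$. Suppose that $NH^i(\sO^h_{Y,y},F)=0$ for all $i\le m$, all $Y$ \'etale over $X$ and all $y\in Y$. Then $NH^i(X,F)=0$ for $i\le m$.
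\end{lem}

\begin{proof}
On the small site of $X$, the zero-section splits $R\pr_*F_\Nis$ as $F_\Nis\oplus\mathcal N$, where $\pr:X\times\A^1\to X$ is the projection. The hypothesis says that the stalks of $\mathcal N$ have no cohomology in degrees $\le m$. Hence $NH^i(X,F)=\H^i(X,\mathcal N)=0$ for $i\le m$.
\end{proof}

The next result contains theorem~\ref{thm:A}.

\begin{thm}\label{thm:Main}
Let $S$ be a quasi-compact and quasi-separated $\Z[1/n]$-scheme, and let $F$ be a homotopy invariant framed presheaf on $\Sm/S$. Suppose that $nF=0$ or that $n_\epsilon F=0$. Then $NH^i(X,F)=0$ for all $X\in\Sm/S$ and all $i$.
\end{thm}

\begin{proof}
We begin with the case of noetherian $S$ and $n_\epsilon F=0$. We show by induction on $m$ that $NH^i(X,F)=0$ for $i\le m$, for all such $S$, $F$ and $X$ at once. There is nothing to prove for $m=-1$, so assume the result for $m-1$.

By lemma~\ref{lem:Local}, it is enough to prove the following. Let $R$ be a noetherian henselian local $\Z[1/n]$-algebra, and let $F$ be a homotopy invariant framed presheaf on $\Sm/R$ killed by $n_\epsilon$. Then $NH^i(R,F)=0$ for $i\le m$.

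For this we use a second induction, on $\dim R$. Let $j:U\to\Spec R$ be the complement of the closed point. The local rings of \'etale $U$-schemes have dimension less than $\dim R$. By the second induction hypothesis and lemma~\ref{lem:Local}, we have
\begin{equation}\label{eqn:Punctured}
NH^i(U,F)=0\quad\text{for } i\le m.
\end{equation}
This holds trivially if $\dim R=0$.

For a bounded below complex of sheaves $\sF$ on $\Sm/R$, consider the maps
\[
R\Gamma(\Spec R,\sF)\to R\Gamma(\A^1_R,\sF)\to R\Gamma(\A^1_k,i^*\sF).
\]
Let $\Phi(\sF)$ be the cone of the first map, and $\Psi(\sF)$ the cone of the composition. These are exact functors of $\sF$, with the following two properties.
\begin{enumerate}
\item[a.] If $\sF$ has cohomology in degrees $\ge a$, then so does $\Psi(\sF)$.
\item[b.] If $j^*\sF$ is acyclic, then $\Phi(\sF)\to\Psi(\sF)$ is a quasi-isomorphism.
\end{enumerate}
For (a), it suffices to note that the composition is split injective. One passes to the stalk at the origin of $\A^1_k$ and then restricts to the zero-section, which lifts to every Nisnevich neighborhood of the origin because $R$ is henselian. For (b), the map $\sF\to i_*i^*\sF$ on $\A^1_R$ is a quasi-isomorphism, and $i_*$ is exact.

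Let $\sG=Rj_*j^*F_\Nis$. The cohomology sheaf $\sH^q(\sG)$ is associated to the presheaf
\[
X\mapsto H^q(X\times_RU,F).
\]
By lemma~\ref{lem:CohTransfers}, this is a framed presheaf killed by $n_\epsilon$. For $q\le m-1$ it is homotopy invariant, by the first induction hypothesis. Theorem~\ref{thm:Fiber} thus gives
\[
\Psi(F_\Nis)=0,\qquad \Psi(\sH^q(\sG))=0\quad\text{for }q\le m-1.
\]
Let $\sC$ be the cone of $F_\Nis\to\sG$. Using (b), we find
\[
\Phi(\sC)\cong\Psi(\sC)\cong\Psi(\sG)\cong\Psi(\tau_{\ge m}\sG).
\]
By (a), this complex has cohomology in degrees $\ge m$. Together with \eqref{eqn:Punctured}, this shows that the outer terms of the exact sequence
\[
H^{i-1}\Phi(\sC)\to NH^i(R,F)\to NH^i(U,F)
\]
vanish for $i\le m$. This completes both inductions.

Next, suppose that $S$ is noetherian and $nF=0$. Lemma~\ref{lem:Local} reduces us to a henselian local base, and lemma~\ref{lem:Torsion} then reduces us to the case just treated.

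In general, write $S$ as a cofiltered limit of $\Z[1/n]$-schemes $S_\alpha$ of finite type, with affine transition maps \cite[appendix C]{TT}. The framed presheaf $F_\alpha(Y):=F(Y\times_{S_\alpha}S)$ on $\Sm/S_\alpha$ satisfies the hypotheses of the theorem. Each $X\in\Sm/S$ descends to a compatible family of $X_\alpha\in\Sm/S_\alpha$ for large $\alpha$. The restriction of $F$ to the small site of $X$ is the colimit of the inverse images of the $F_\alpha$. Hence $H^i(X,F)=\varinjlim H^i(X_\alpha,F_\alpha)$, and likewise for $X\times\A^1$. The result follows from the noetherian case.
\end{proof}

\begin{cor}
Let $S$ be as in theorem~\ref{thm:Main}, and let $F$ be any homotopy invariant framed presheaf on $\Sm/S$. Then $n$ acts invertibly on the groups $NH^i(X,F)$. In particular, these groups are $\Q$-vector spaces if $S$ is a $\Q$-scheme.
\end{cor}

\begin{proof}
Apply theorem~\ref{thm:Main} to the presheaf kernel and cokernel of $n:F\to F$.
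\end{proof}

\section{Moving lemmas}\label{sec:Moving}

Throughout this section, $k$ is an arbitrary field, and $G$ is a homotopy invariant presheaf with traces on the smooth affine $k$-schemes. We make no torsion assumption.

\subsection{Admissible systems}
Fix a non-empty finite reduced closed subscheme $\Sigma\subset\A^1=\Spec k[y]$, with monic equation $\theta(y)$. A {\em neighborhood} of $\Sigma$ is an \'etale map $\pi:V\to\A^1$, with $V$ affine, such that $\pi^{-1}(\Sigma)\to\Sigma$ is an isomorphism. We identify $\pi^{-1}(\Sigma)$ with $\Sigma$, put $V^\circ:=V\setminus\Sigma$, and form the complex
\[
K(V):=[G(V)\to G(V^\circ)]
\]
in degrees $0$ and $1$.

Let $X$ and $Y$ be neighborhoods of $\Sigma$. An {\em admissible system} from $X$ to $Y$ is a system $(P,Z,f)$ over $X$ together with a morphism $g:P\to Y$ such that
\[
g(Z\times_XX^\circ)\subset Y^\circ.
\]
By (T1) and (T3), it defines a map of complexes $K(Y)\to K(X)$. In degree $0$ this map is $[f]_Z\circ g^*$. In degree $1$ it is given by the same formula on $(P\times_XX^\circ)\cap g^{-1}(Y^\circ)$.

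We use two observations repeatedly. First, if $g(Z)\subset Y^\circ$, the map is null-homotopic: the trace on $g^{-1}(Y^\circ)$ gives the homotopy $G(Y^\circ)\to G(X)$. Second, suppose that $f$ and $Z$ depend on a parameter $\lambda\in\A^1$, that $P$ and $g$ do not, and that the part of the support over $X^\circ\times\A^1$ maps to $Y^\circ$. Then $\lambda=0$ and $\lambda=1$ give the same map, by lemma~\ref{lem:Homotopy}. We call such a family an {\em admissible homotopy}.

In what follows, $g$ is always the evident projection. We write $x$ for the coordinate pulled back from the source $X$, and $y$ for the coordinate pulled back from the target $Y$.

\subsection{Moving the diagonal}

\begin{lem}\label{lem:Move1}\
\begin{enumerate}
\item For every neighborhood $V$, the map $\pi^*:K(\A^1)\to K(V)$ has a right inverse up to homotopy.
\item Let $q\in k[x][y]$ be monic in $y$, of degree at least $\deg\theta+2$, with $q\equiv y-x$ modulo $\theta(y)$. Then $q$ is an admissible system from $\A^1$ to $\A^1$, and the map it defines is homotopic to the identity of $K(\A^1)$.
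\item $H^0K(\A^1)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\bar V$ be the regular projective completion of $V$. Choose $e\in\sO(V)$ with a pole at every point of $\bar V\setminus V$. Choose $d\ge2$ so large that $y/(\theta e^d)$ and $1/(\theta e^d)$ vanish at these points.

On $V\times V$, regarded as a scheme over the first factor, write $e'$ and $e$ for the pull-backs of $e$ from the first and second factors. Put
\[
f_\lambda:=y-x+\theta(y)(e-\lambda e')^d.
\]
The function $f_\lambda/(\theta e^d)$ is regular and equal to $1$ along $V\times(\bar V\setminus V)\times\A^1$. Hence $V(f_\lambda)$ is closed in $V\times\bar V\times\A^1$. Being proper and affine over $V\times\A^1$, it is finite. At a point of $V(f_\lambda)$ where $\theta(y)=0$, we have $y=x$, and so $\theta(x)=0$. Thus $f_\lambda$ is an admissible homotopy from $V$ to $V$.

The system $f_0=y-x+\theta(y)e^d$ is the base change by $\pi$ of an admissible system from $\A^1$ to $V$. The map it defines therefore factors through $\pi^*$.

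The function $f_1$ is congruent to $y-x$ modulo the square of the ideal of the diagonal $\Delta$. As $\pi$ is \'etale, it follows that $V(f_1)=\Delta\amalg Z'$. By lemma~\ref{lem:Homotopy}(2) and (T5), $\Delta$ contributes the identity of $K(V)$. A point where $\theta(y)=0$ and $y=x$ lies on $\Delta$, because $\pi$ is an isomorphism over $\Sigma$. So $Z'$ maps to $V^\circ$, and contributes a null-homotopic map. This proves (1).

Taking $V=\A^1$ and $e=y$ proves (2) for $q_0=y-x+\theta(y)y^d$, for any $d\ge2$. In general, choose $d$ so that $q$ and $q_0$ have the same degree in $y$, and use the admissible homotopy $(1-\lambda)q_0+\lambda q$.

For (3), take $\alpha\in H^0K(\A^1)$. Then $\alpha=[q_0]g^*\alpha$ by (2). The linear homotopy between monic polynomials of the same degree shows that $[q_0]=[1+\theta(y)y^d]$. The last system has support in $\theta(y)\ne0$, where $g^*\alpha$ vanishes. So $\alpha=0$ by (T3).
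\end{proof}

\subsection{Degenerating the neighborhood}
Call a neighborhood $V$ {\em standard} if there is a polynomial $Q\in k[y][z]$, monic in $z$, with
\[
Q\equiv z^r(z-1)\mod\theta(y)
\]
for some $r\ge0$, such that $V$ is an open subscheme of $\Gamma:=V(Q)\subset\A^2$ with finite complement, $\pi=y$, and $\pi^{-1}(\Sigma)=\Sigma\times\{1\}$.

\begin{lem}\label{lem:Standard}
Every neighborhood of $\Sigma$ contains a standard one as an open subscheme.
\end{lem}

\begin{proof}
We may assume that every component of $V$ meets $\Sigma$. Let $\tilde V$ be the normalization of $\A^1$ in $V$. It is finite and flat over $\A^1$, and contains $V$ as an open subscheme. Its fiber over $\Sigma$ is $\Sigma\amalg\Sigma'$ for some closed subscheme $\Sigma'$. Choose $z\in\sO(\tilde V)$ equal to $1$ on $\Sigma$ and to $0$ on $\Sigma'$, and let $Q$ be its characteristic polynomial over $k[y]$. This satisfies the required congruence.

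The map $\tilde V\to\Gamma$ is finite and surjective, and the inverse image of $\Sigma\times\{1\}$ is $\Sigma$. Both curves are \'etale over $\A^1$ along these subschemes. So the map is finite \'etale of degree one over an open neighborhood of $\Sigma\times\{1\}$. Shrinking $V$ accordingly, we may assume that $V$ is open in $\Gamma$. Since $\tilde V\setminus V$ is finite, so is $\Gamma\setminus V$.
\end{proof}

\begin{lem}\label{lem:Move2}
If $V$ is standard, then $\pi^*:K(\A^1)\to K(V)$ has a left inverse up to homotopy.
\end{lem}

\begin{proof}
Let $\Xi$ be the finite set $\Gamma\setminus V$; it contains $\Sigma\times\{0\}$ if $r>0$. Choose $c\in k[y,z]$ equal to $1$ on $\Sigma\times\{1\}$ and to $0$ on $\Xi$. Choose a monic $b\in k[y]$ which is divisible by $\theta$ and vanishes on $\Xi$. Put
\begin{align*}
f&:=b(y)^d+c\cdot(y-x)+1-c,\\
Q_\lambda&:=(1-\lambda)z^r(z-1)+\lambda Q.
\end{align*}

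Give $x$ and $\lambda$ weight $0$, give $y$ weight $1$, and give $z$ a weight greater than the degree of $Q$ in $y$. For $d$ large, the leading forms of $f$ and $Q_\lambda$ are $y^{d\deg b}$ and $z^{r+1}$. Hence $V(f,Q_\lambda)$ is finite over $\Spec k[x,\lambda]$.

Consider a point of $V(f,Q_\lambda)$ with $\theta(y)=0$. There $z^r(z-1)=0$. Since $f=1$ over $\Xi$, we must have $z=1$, and then $f=y-x$, so $\theta(x)=0$. Thus $(f,Q_\lambda)$ is an admissible homotopy from $\A^1$ to $\A^1$.

For $\lambda=0$, the support splits into a part with $z=1$ and a part with $z^r=0$. The second part does not meet $\theta(y)=0$, so it contributes a null-homotopic map. On the first part, lemma~\ref{lem:Homotopy}(2) allows us to replace the equations by $(f(x,y,1),z-1)$. By (T4), we may then replace them by the single equation $f(x,y,1)$. For $d$ large, lemma~\ref{lem:Move1}(2) applies to this polynomial. So the map for $\lambda=0$ is homotopic to the identity.

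For $\lambda=1$, the support lies in $\A^1\times V$, since $f=1$ over $\Xi$. Let $h$ and $\delta$ be the restrictions of $z$ and $\partial Q/\partial z$ to $V$, and let $f_V$ be the restriction of $f$ to $\A^1\times V$. The function $\delta$ is a unit. By (T3), we may pull back along the \'etale map $V\times\Spec k[z]\to\Spec k[y,z]$, lifting the support to the graph of $h$. Modulo the square of the ideal of this support, we have
\[
\begin{pmatrix}f\\Q\end{pmatrix}\equiv
\begin{pmatrix}\delta^{-1}&*\\0&\delta\end{pmatrix}
\begin{pmatrix}\delta f_V\\z-h\end{pmatrix}.
\]
By lemma~\ref{lem:Homotopy}(2) and (T4), the map for $\lambda=1$ is $\pi^*$ followed by the map $K(V)\to K(\A^1)$ defined by the admissible system $\delta f_V$. This is the required left inverse.
\end{proof}

\begin{prop}\label{prop:Line}
Let $\sG$ be the sheaf associated to $G$ on the small Nisnevich site of $\A^1_k$. Then $G(k)\to R\Gamma(\A^1_k,\sG)$ is a quasi-isomorphism.
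\end{prop}

\begin{proof}
For a closed point $w$ of $\A^1$, let $\sO_w$ be the henselian local ring and $L_w$ its fraction field. Nisnevich coverings of fields and of henselian local rings split. So, by excision, the local cohomology groups $H^0_w$ and $H^1_w$ of $\sG$ are the kernel and cokernel of $G(\sO_w)\to G(L_w)$, and $H^i_w=0$ for $i\ge2$. The localization sequences, in the limit over $\Sigma$, show that $H^i(\A^1,\sG)=0$ for $i\ge2$, and give an exact sequence
\[
0\to\bigoplus_wH^0_w\to H^0(\A^1,\sG)\to G(k(y))\to\bigoplus_wH^1_w\to H^1(\A^1,\sG)\to0.
\]

By lemmas~\ref{lem:Move1} and \ref{lem:Move2}, the map $K(\A^1)\to K(V)$ is a quasi-isomorphism for every standard $V$. By lemma~\ref{lem:Standard}, the colimit of these $K(V)$ is $\bigoplus_{w\in\Sigma}[G(\sO_w)\to G(L_w)]$. Using lemma~\ref{lem:Move1}(3) and $G(k)=G(\A^1)$, we find that $H^0_w=0$ and that
\[
0\to G(k)\to G(\A^1\setminus\Sigma)\to\bigoplus_{w\in\Sigma}H^1_w\to0
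\]
is exact. Taking the limit over $\Sigma$ completes the proof.
\end{proof}

\section{Passing to the closed fiber}\label{sec:Fiber}

We return to the setting of theorem~\ref{thm:Fiber}. Thus $R$ is a noetherian henselian local ring with residue field $k$, the integer $n$ is invertible in $R$, and $F$ is a homotopy invariant framed presheaf on $\Sm/R$ with $n_\epsilon F=0$.

For an $R$-scheme $T$, we write $T_k$ for its closed fiber. A {\em henselian model} is the henselization of a smooth affine $R$-scheme along its closed fiber. It is noetherian, affine, and essentially smooth over $R$.

\subsection{Compactifications}
Let $T$ be a henselian model, and let $t$ be the coordinate on $\A^1_T$. Let $C\to\A^1_T$ be an \'etale map, with $C$ affine, such that $C_k\to\A^1_{T_k}$ is an isomorphism. The sections $t=0$ and $t=1$ lift uniquely to sections $s_0,s_1:T\to C$, which we identify with their images.

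Every closed point of $T$ lies in $T_k$. Hence a closed subscheme of $C$ which is finite over $T$ is contained in every open neighborhood of $C_k$. By {\em shrinking} $C$, we mean replacing it by an affine open neighborhood of $C_k$. After shrinking, we may and do assume that the divisor of $t$ on $C$ is $s_0$.

The following is a form of the contraction construction of \cite[\S6.7]{BLR}.

\begin{lem}\label{lem:Compactify}
After shrinking $C$, there is an open immersion of $C$ into a projective $T$-scheme $\bar C$ such that $s_0$ is an ample Cartier divisor on $\bar C$, and such that $B:=(\bar C\setminus C)_{\rm red}$ is finite over $T$.
\end{lem}

\begin{proof}
By Zariski's main theorem, $C$ is open in a scheme $C'$ which is finite over $\P^1_T$. The section $s_0$ is an effective Cartier divisor on $C'$, and $\sO(ms_0)|_{s_0}$ is free on $t^{-m}$. As $s_0$ is affine, the maps
\[
H^1_{\rm Zar}(C',\sO((m-1)s_0))\to H^1_{\rm Zar}(C',\sO(ms_0))
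\]
are surjective. These are noetherian modules, so the maps are isomorphisms for large $m$. For such an $m$ there is a global section $w$ of $\sO(ms_0)$ which generates it along $s_0$. The sections $w$ and $1$ define a proper morphism $\varphi:C'\to\P^1_T$ with $\varphi^{-1}(\infty)=ms_0$.

Let $C'\to\bar C\to\P^1_T$ be the Stein factorization of $\varphi$. The set $\Omega$ of points isolated in their $\varphi$-fiber is open in $C'$, maps to $\bar C$ by an open immersion, and is the full inverse image of its image \cite[4.4.1]{EGA}. Clearly $\Omega$ contains $s_0$. It also contains $C_k$, since over a point of $T_k$ the fiber of $C$ is an affine line on which $\varphi$ is not constant. We shrink $C$ so that $C\subset\Omega$.

The inverse image of $\infty$ under the finite map $\bar C\to\P^1_T$ is $ms_0$, so $s_0$ is ample. The scheme $B$ is proper over $T$ and closed in the affine scheme $\bar C\setminus s_0$, so it is finite over $T$.
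\end{proof}

\begin{lem}\label{lem:Root}
There is a line bundle $M$ on $\bar C$, a generator $\tau$ of $M|_B$, and an isomorphism $M^{\otimes n}\cong\sO(s_0-s_1)$ taking $\tau^n$ to $1$. Moreover, $M$ is trivial on an open neighborhood of $C_k$ in $C$.
\end{lem}

\begin{proof}
We follow \cite{SV} for the first assertion. Let $j:C\to\bar C$ be the inclusion and $p:C\to T$ the projection. The group $\Pic(\bar C,B)$ of line bundles trivialized on $B$ is $H^1_\et$ of the kernel of $\G_{m,\bar C}\to\G_{m,B}$. The Kummer sequence gives an injection
\[
\Pic(\bar C,B)/n\hookrightarrow H^2_\et(\bar C,j_!\mu_n)=H^2_\et(T,Rp_!\mu_n).
\]
The \'etale cohomology of an affine henselian pair with torsion coefficients may be computed on the closed subscheme \cite{GabberAffine}. By proper base change, the restriction of $Rp_!\mu_n$ to $T_k$ is $\Z/n[-2]$. So the right-hand group is $H^0(T_k,\Z/n)$. The value of the class of $\sO(s_0-s_1)$ at a geometric point of $T_k$ is the degree of the divisor $(0)-(1)$ on the affine line, which is zero. This gives $M$ and $\tau$.

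Let $W$ be the reduced closure of the diagonal copy of $C_k=\A^1_{T_k}$ in $\bar C_k\times_{T_k}\P^1_{T_k}$. The projection $W\to\P^1_{T_k}$ is proper, and is an isomorphism over $\A^1_{T_k}$. The points of $W$ over $\infty$ map to $B$, so the projection is finite. As $\P^1_{T_k}$ is normal, it is an isomorphism.

We obtain a morphism $\nu:\P^1_{T_k}\to\bar C$ which extends the inclusion of $C_k$ and sends $\infty$ into $B$. The bundle $\nu^*M$ has degree zero on the fibers and is trivial along $\infty$, so it is trivial. Thus $M|_{C_k}$ has a generator, and we lift it to a section of $M$ over the affine scheme $C$.
\end{proof}

\subsection{Comparing sections}

\begin{prop}\label{prop:Sections}
The maps $s_0^*,s_1^*:F(C)\to F(T)$ are equal.
\end{prop}

\begin{proof}
We may shrink $C$, so take $\bar C$, $B$, $M$ and $\tau$ as above. The bundle $M$ is trivial along $s_1$. Since $s_0$ is ample, for large $r$ there are sections
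\[
\sigma_0\in H^0(\bar C,\sO(rs_0)),\qquad\sigma_1\in H^0(\bar C,M(rs_0)),
\]
with $\sigma_0|_B=1$ and $\sigma_1|_B=\tau$, and such that $\sigma_i$ is a generator along $s_i$. Let $1_{s_i}$ be the canonical section of $\sO(s_i)$. Then
\[
\rho_0:=1_{s_0}\cdot\sigma_0^n\quad\text{and}\quad\rho_1:=1_{s_1}\cdot\sigma_1^n
\]
are sections of $\sO((nr+1)s_0)$, and both are equal to $1$ on $B$. Let $f_i:=t^{nr+1}\rho_i\in\sO(C)$.

The zero scheme of $(1-\lambda)\rho_0+\lambda\rho_1$ is closed in $\bar C\times\A^1$ and contained in the affine scheme $C\times\A^1$. It is therefore finite over $T\times\A^1$, and lemma~\ref{lem:Homotopy} gives
\[
[f_0]=[f_1]:F(C)\to F(T).
\]

Now $V(f_i)=s_i\amalg V(\sigma_i^n)$, and $V(\sigma_i)$ is finite over $T$. By lemma~\ref{lem:Root}, $V(\sigma_i)$ has an affine open neighborhood in $C\setminus s_i$ on which $M$ is trivial. There we can write $f_i=u_ig_i^n$, with $u_i$ a unit and $V(g_i)=V(\sigma_i)$. By (T3) and lemma~\ref{lem:Power}, this part of the support contributes zero to $[f_i]$.

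Hence $[f_i]=\un{c_i}\circ s_i^*$, where $c_i\in\sO(T)^\times$ is the value of $df_i/dt$ along $s_i$. So $\un{c_0}s_0^*=\un{c_1}s_1^*$. Composing with the pull-back $F(T)\to F(C)$ shows that $\un{c_0}=\un{c_1}$ on $F(T)$. As this operator is invertible, $s_0^*=s_1^*$.
\end{proof}

We need the following lifting results \cite{Elkik}, \cite[Tags 07M7, 07M8, 04D1]{Stacks}. Smooth and \'etale algebras over a quotient $A/I$ lift to smooth and \'etale algebras over $A$. If $Y$ is a smooth affine $A$-scheme, then an $A/I$-point of $Y$ extends to an \'etale $A$-algebra $A'$ with $A'/IA'=A/I$.

In particular, every smooth affine $k$-scheme is the closed fiber of a henselian model, and every morphism between the closed fibers of two henselian models lifts.

\begin{cor}\label{cor:Lifts}
Let $a,b:T\to T'$ be $R$-morphisms of henselian models with $a_k=b_k$. Then $a^*=b^*:F(T')\to F(T)$.
\end{cor}

\begin{proof}
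Each element of $F(T')$ comes from a smooth affine $R$-scheme $Y$, so we may replace $T'$ by $Y$. Let $I$ be the ideal of $T_k$ in $T$. The closed subscheme of $\A^1_T$ defined by $I\cdot t(t-1)$ is obtained by gluing $\A^1_{T_k}$ and $T\times\{0,1\}$ along $T_k\times\{0,1\}$. We map it to $Y$ using $a_k\circ\pr$, $a$ and $b$. This map extends to a scheme $C$ of the type considered above, and the extension restricts to $a$ on $s_0$ and to $b$ on $s_1$. Now apply proposition~\ref{prop:Sections}.
\end{proof}

\subsection{Traces on the closed fiber}
By corollary~\ref{cor:Lifts}, there is a presheaf $\bar F$ on smooth affine $k$-schemes such that $\bar F(T_k)=F(T)$, naturally in the henselian model $T$.

\begin{prop}\label{prop:Descend}
The presheaf $\bar F$ is homotopy invariant and has traces.
\end{prop}

\begin{proof}
The henselization of $\A^1_T$ along its closed fiber is the limit of the schemes $C$ considered above. So the two restrictions $\bar F(T_k\times\A^1)\to\bar F(T_k)$, at $0$ and at $1$, agree for all $T$, by proposition~\ref{prop:Sections}. Using the multiplication $\A^1\times\A^1\to\A^1$, this implies homotopy invariance \cite[lemma 2.16]{MVW}. It is clear that $\bar F$ takes disjoint unions to products.

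Let $(P_k,Z_k,f)$ be a system over $T_k$. Lift $P_k$ to an affine scheme $P$ \'etale over $\A^m_T$. Its henselization $P^h$ along $P_k$ is a henselian model, and as a scheme over $\A^m_T$ it does not depend on the choice of $P$. Lift $f$ to a sequence $\tilde f$ of functions on $P$.

Since $(T,T_k)$ is a henselian pair, there is a unique open and closed subscheme $Z$ of $V(\tilde f)$ which is finite over $T$ and has closed fiber $Z_k$. This follows from Zariski's main theorem and the lifting of idempotents \cite[Tags 09XH, 09XI]{Stacks}. The pair $(Z,Z_k)$ is henselian, so $Z$ lifts uniquely to every \'etale neighborhood of $P_k$ in $P$. By (T3), the resulting traces are compatible, and define a map
\[
[f]_{Z_k}:\bar F(P_k)=F(P^h)\to F(T)=\bar F(T_k).
\]

Let $\tilde f'$ be a second lifting, which we may assume to be defined on the same $P$. Carry out the construction for $(1-\lambda)\tilde f+\lambda\tilde f'$ over the henselization of $\A^1_T$ along its closed fiber. Restricting to $\lambda=0$ and $\lambda=1$, and using (T1) and proposition~\ref{prop:Sections}, we see that $\tilde f$ and $\tilde f'$ define the same map.

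It remains to check the rules of definition~\ref{def:Traces}. Each instance of a rule over $T_k$ lifts to an instance of the same rule over $T$. For (T1) we lift the morphism of bases; this also shows that the choice of $T$ is immaterial. For (T2) we use the uniqueness of $Z$. For (T3) we lift the \'etale map; then $Z'\to Z$ is finite \'etale and an isomorphism on closed fibers, hence an isomorphism. For (T4) we lift the function $h$, and for (T5) the section $s$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:Fiber}]
Let $Y_k$ be affine and \'etale over $\A^1_k$. Lift it to an affine scheme $Y$ \'etale over $\A^1_R$. The \'etale neighborhoods of $Y_k$ in $Y$ are cofinal among the \'etale $\A^1_R$-schemes receiving a map from $Y_k$. So the presheaf inverse image of $F$ under $i$ takes the value $F(Y^h)=\bar F(Y_k)$ on $Y_k$.

It follows that $i^*F_\Nis$ is the sheaf associated to $\bar F$ on the small site of $\A^1_k$. Since $R$ is henselian, $\bar F(k)=F(R)$. The theorem now follows from propositions~\ref{prop:Descend} and \ref{prop:Line}.
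\end{proof}

\section{Effective motives over a base}\label{sec:Motives}

\subsection{The Suslin complex}
Let $S$ be a noetherian scheme of finite dimension, and let $\Lambda$ be a commutative ring. We recall what we need from \cite[\S\S5.2, 10, 11.1]{CD}.

Let $D^{tr}(S,\Lambda)$ be the derived category of Nisnevich sheaves of $\Lambda$-modules with transfers on $\Sm/S$, and let $\Lambda^{tr}_S(X)$ be the sheaf represented by $X$. Sheafification preserves transfers, and
\[
\Hom_{D^{tr}(S,\Lambda)}(\Lambda^{tr}_S(X),K[i])=\H^i_\Nis(X,K).
\]
A complex $K$ is {\em $\A^1$-local} if these groups are homotopy invariant in $X$. The category $DM^\eff(S,\Lambda)$ is the localization of $D^{tr}(S,\Lambda)$ with respect to the maps $\Lambda^{tr}_S(X\times\A^1)\to\Lambda^{tr}_S(X)$. It is equivalent to the full subcategory of $\A^1$-local complexes. We write $M_S(X)$ for the image of $\Lambda^{tr}_S(X)$.

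The Suslin complex $C_*K$ is the direct sum total complex of $K(-\times\Delta^\bullet)$. Its cohomology presheaves are homotopy invariant, and $K\to C_*K$ is an isomorphism in $DM^\eff(S,\Lambda)$. These two facts are formal, and hold over any base.

\begin{thm}\label{thm:DM}
Suppose that $\Lambda$ is killed by an integer invertible on $S$.
\begin{enumerate}
\item For every $K$, the complex $C_*K$ is $\A^1$-local, and
\[
\Hom_{DM^\eff(S,\Lambda)}(M_S(X),K[i])=\H^i_\Nis(X,C_*K).
\]
\item If $K$ has cohomology sheaves in degrees $\le0$, then so does its $\A^1$-localization.
\item A complex is $\A^1$-local if and only if its cohomology sheaves are homotopy invariant. Thus the standard $t$-structure restricts to a $t$-structure on $DM^\eff(S,\Lambda)$, whose heart is the category of homotopy invariant Nisnevich sheaves of $\Lambda$-modules with transfers.
\end{enumerate}
\end{thm}

\begin{proof}
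Every $X\in\Sm/S$ has finite Nisnevich cohomological dimension. The hypercohomology spectral sequence therefore shows that a complex with strictly homotopy invariant cohomology sheaves is $\A^1$-local. By theorem~\ref{thm:Main}, this applies to $C_*K$, and to any complex with homotopy invariant cohomology sheaves. This proves (1) and one direction of (3).

For (2), we may assume that $K$ is concentrated in degrees $\le0$, and then so is $C_*K$. Finally, if $K$ is $\A^1$-local, then $K\to C_*K$ is a quasi-isomorphism by (1). The cohomology sheaves of $C_*K$ are homotopy invariant by theorem~\ref{thm:Main}.
\end{proof}

The same argument applies to spectra with framed transfers.

\begin{cor}
Let $E$ be an additive presheaf of spectra on $\Corr_S$, and let $n$ be invertible on $S$. Then the motivic localization of the presheaf of spectra $E/n$ is the Nisnevich sheafification of $|E(-\times\Delta^\bullet)|/n$. In particular, it is a connective sheaf if $E$ is connective.
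\end{cor}

\begin{proof}
The homotopy presheaves of $|E(-\times\Delta^\bullet)|/n$ are homotopy invariant framed presheaves killed by $n^2$. By theorem~\ref{thm:Main} and the descent spectral sequence, the sheafification is $\A^1$-invariant.
\end{proof}

\begin{rem}
These connectivity statements concern $\A^1$-localization only. We make no claim about the effect of inverting the Tate object.
\end{rem}

\subsection{Singular schemes}

\begin{cor}\label{cor:Singular}
Let $X$ be a quasi-compact and quasi-separated $\Z[1/n]$-scheme. The map $H^i_\Nis(X,\sF)\to H^i_\Nis(X\times\A^1,\sF)$ is an isomorphism for all $i$, for each of the following Nisnevich sheaves $\sF$ on $\Sm/X$:
\begin{enumerate}
\item the sheaf $\sH^q(\mu_n^{\otimes j})$ associated to $H^q_\et(-,\mu_n^{\otimes j})$;
\item the sheaf $\sK_q/n$ associated to $K_q(-)/n$, for any $q\in\Z$;
\item the homotopy sheaves of $E/n$, for any motivic spectrum $E$ over $X$.
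\end{enumerate}
\end{cor}

\begin{proof}
We apply theorem~\ref{thm:Main} with $S=X$. The presheaves in (1) and (2) have transfers for finite flat morphisms, compatible with composition and base change, so they are framed presheaves. The first is homotopy invariant by the acyclicity of the affine line in \'etale cohomology. The second is homotopy invariant because $n$ acts invertibly on $NK_q$ \cite{Weibel}, \cite[\S9]{TT}. In (3), the homotopy presheaves are homotopy invariant and killed by $n^2$, and they have framed transfers by the reconstruction theorem of \cite{Hoyois}.
\end{proof}

In particular, if $\alpha$ is the change of topology from \'etale to Nisnevich, the hypercohomology of the Beilinson--Lichtenbaum complexes $\tau_{\le j}R\alpha_*\mu_n^{\otimes j}$ is homotopy invariant on all such $X$.

\subsection{Other coefficients}
We finish by showing that the restriction on the coefficients is necessary. Compare the examples over one-dimensional bases in \cite{DKO}.

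\begin{proof}[Proof of theorem~\ref{thm:B}]
Theorem~\ref{thm:Main} shows that (1) implies (2), and (2) clearly implies (3).

Suppose that (1) fails. Then we are in one of two cases. In the first case, $\Lambda':=\Lambda\otimes\Q$ is non-zero, and we let $s$ be any closed point of $S$. In the second case, there is a prime $p$, not invertible on $S$, such that $\Lambda':=\Lambda/p$ is non-zero, and we let $s$ be a closed point of residue characteristic $p$.

Since $S$ is connected and of positive dimension, $\dim\sO_{S,s}>0$. So there is a local homomorphism from $\sO_{S,s}$ to a complete discrete valuation ring $R$, and an element $a$ of the maximal ideal of $\sO_{S,s}$ with non-zero image in $R$. In the second case, if $p\neq0$ in $R$, we take $a=p$.

We claim that $(1+at)\otimes1$ is non-zero in $R[[t]]^\times\otimes\Lambda'$. In the first case this holds because $1+at$ has infinite order. In the second case, we must see that $1+at$ is not a $p$th power. This is clear if $p=0$ in $R$. Otherwise, the coefficient of $t^p$ in $(1+pt)^{1/p}$ is $\prod_{i=0}^{p-1}(1-ip)/p!$, which is not in $R$.

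The presheaf $\G_m\otimes\Lambda'$ on $\Sm/R$ is homotopy invariant, and has transfers given by norms. Let $G$ be the quotient whose value on a connected $Y$ is $\sO(Y)^\times\otimes\Lambda'$ if $Y$ meets the closed fiber, and zero otherwise. There is no non-zero finite correspondence from a connected smooth $R$-scheme which meets the closed fiber to one which does not. So $G$ is again a homotopy invariant presheaf with transfers. Define $F$ on $\Sm/S$ by
\[
F(Y):=G(Y\times_S\Spec R).
\]
This is a homotopy invariant presheaf of $\Lambda$-modules with transfers, and it vanishes on schemes with empty fiber over $s$.

Let $X$ be an affine open neighborhood of $s$ on which $a$ is defined. Cover $\A^1_X$ by the open subset where $1+at$ is invertible and the complement of $\A^1_s$. The sections $(1+at)\otimes1$ and $0$ glue to a section $\xi\in F_\Nis(\A^1_X)$, which vanishes along $t=0$.

The scheme $\Spec R[[t]]$ maps compatibly to all Nisnevich neighborhoods of the origin of $\A^1_s$ in $\A^1_X$. This gives a homomorphism from the stalk of $F$ at that point to $R[[t]]^\times\otimes\Lambda'$, which sends $\xi$ to $(1+at)\otimes1$. Thus $\xi\ne0$, so $F_\Nis$ is not homotopy invariant, and (3) fails.
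\end{proof}

\begin{rem}
Over a perfect field, Voevodsky's theorem also holds for the Zariski topology. Theorem~\ref{thm:A} does not. Make the same construction with $\Lambda'=\F_\ell$, for a prime $\ell$ invertible on $S$. The section $\xi$ is defined in the Zariski sheafification of $F$. It is non-zero there, because $1+at$ is not an $\ell$th power in the fraction field of $R[t]$.
\end{rem}

\end{document}
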